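\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mS}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\vr}{\varphi}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Generic weak KAM solutions are not classical]
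{Generic nonexistence of classical solutions of the Hamilton-Jacobi equation in the smooth topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every time periodic Tonelli Lagrangian on a torus of any dimension, we prove that the Hamilton-Jacobi equation has no $C^1$ solution for an open and dense set of potentials in the $C^\infty$ topology. For a generic smooth potential, the Aubry and Ma\~n\'e sets are nowhere dense.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Consider a closed connected Riemannian manifold $M$ of positive dimension and a smooth Lagrangian $L:TM\times\R\to\R$. Write $Q=M\times\mS^1$, where $\mS^1=\R/\Z$. A {\it potential} is a function $V\in C^\infty(Q)$. We work under the conditions of Mather~\cite{M1}, with completeness understood as in~\cite{BC}:
\begin{enumerate}
\item {\it Convexity.} The Hessian $L_{vv}$ is positive definite everywhere.
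\item {\it Superlinearity.} $L(x,v,t)/|v|\to\infty$ uniformly as $|v|\to\infty$.
\item {\it Periodicity.} $L$ has period one in $t$.
\item {\it Completeness.} For each potential $V$, the solutions of the Euler-Lagrange equation of $L-V$ exist for all time.
\end{enumerate}

Let $H(x,p,t)$ be the Legendre transform of $L$. We write $q=(x,t)$ for points of $Q$ and $\theta=(p,E)$ for covectors on $Q$, and we set
\[
\HH(q,\theta)=H(x,p,t)+E .
\]
The Hamilton-Jacobi equation of $L-V$ is
\begin{equation}\label{HJ}
\HH(q,d_qu)+V(q)=c .
\end{equation}

\begin{definition}
A {\it classical solution} for $V$ is a function $u\in C^1(Q)$ which satisfies~\eqref{HJ} for some constant $c$. Its {\it characteristics} are the integral curves of the vector field
\[
X(q)=\HH_\theta(q,d_qu)=\bigl(H_p(x,d_xu,t),1\bigr).
\]
We denote by $\cG$ the set of potentials which have a classical solution.
\end{definition}

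Contreras, Iturriaga and S\'anchez-Morgado~\cite{CIS} proved that~\eqref{HJ} has weak KAM solutions when $c$ is the critical value $c(L-V)$, and they described all of them in terms of the Aubry set. These solutions are Lipschitz. If the Aubry set is all of $Q$, they are classical.

Recall that a curve $\ga:\R\to M$ is {\it semistatic} if each of its segments minimizes the action of $L-V+c(L-V)$ among the curves, of any positive duration, with the same endpoints in $Q$. The (projected) {\it Ma\~n\'e set} $\cN(V)\subset Q$ is the union of the graphs of the semistatic curves. It contains the Aubry set.

Ma\~n\'e's conjecture~\cite{Ma} predicts that for a generic potential these sets reduce to one periodic orbit. In the $C^2$ topology this was proved by Du, Su and Thieullen~\cite{DST}, after the work of Figalli and Rifford~\cite{FR}, Contreras, Figalli and Rifford~\cite{CFR}, and Contreras~\cite{C}. In the $C^\infty$ topology the general results concern the number of minimizing measures and the relation of their supports to the Aubry set~\cite{Ma,CP,BC}. They leave open the opposite extreme to the conjecture: an open set of potentials for which the Aubry set is the whole space. We exclude this on tori of every dimension, and on some other manifolds.

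\begin{definition}
The manifold $M$ is {\it admissible} if it is a smooth fibre bundle over a torus $\T^b$, $b\ge0$, whose fibre is closed and connected and has nonzero Euler characteristic.
\end{definition}

Every torus is admissible, the fibre being a point.

\begin{theorem}\label{main}
Let $M$ be admissible. The potentials for which~\eqref{HJ} has no classical solution form an open and dense subset of $C^\infty(Q)$.
\end{theorem}

\begin{theorem}\label{nowhere}
Let $M$ be admissible. For $V$ in a residual subset of $C^\infty(Q)$, the Ma\~n\'e set $\cN(V)$ is nowhere dense in $Q$. Hence so is the Aubry set.
\end{theorem}

Subtracting a closed one-form from $L$ preserves our hypotheses, so we also obtain the following.

\begin{corollary}
Let $M$ be admissible and fix a countable subset of $H^1(M,\R)$. For a generic smooth potential and each class in that subset, the Aubry set is nowhere dense and no weak KAM solution is $C^1$.
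\end{corollary}

The graph of the differential of a classical solution is an invariant Lagrangian graph. The usual way to destroy such a graph is to add a small bump. This needs either a Liouville rotation number, as in Mather~\cite{M2}, or a topology of bounded differentiability, as in Cheng and Wang~\cite{CW}. By the KAM theorem, a smooth Diophantine torus survives every $C^\infty$ small perturbation, although its cohomology class may move. To prove theorem~\ref{main} we must therefore be able to change the rotation vector at a fixed cohomology class. We have to do this with potentials alone, and for a graph which is only known to be Lipschitz.

The proof is by contradiction. In section~\ref{classical} we show that on the interior of $\cG$ the characteristics become dense at a polynomial rate. In section~\ref{oscillating} we construct rapidly oscillating potentials which imitate, up to a canonical transformation, a change of cohomology class of size $\eta$. The error is smaller than any prescribed power of $\eta$. In section~\ref{closing} the polynomial rate is used to show that the drift produced by these potentials exceeds the error. A fixed point argument then closes a characteristic, which contradicts section~\ref{classical}.

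Several ingredients are borrowed. Potentials which vanish along a chosen orbit go back to Ma\~n\'e~\cite{Ma}. The effective energy of an oscillating field is Kapitza's~\cite[\S30]{LL}, and we compute it by averaging with Lie series~\cite{AKN}. The choice of the squared amplitudes of several waves so as to produce a prescribed function is modelled on Nash~\cite{N}.

\begin{remark}
We do not prove Ma\~n\'e's conjecture: the periodic orbit in section~\ref{closing} is obtained under an assumption which turns out to be false. Admissibility is used only in that section, and we do not know whether it can be removed. The potentials must be allowed to depend on time. For potentials on $M$ alone, theorem~\ref{main} fails already on the circle~\cite[Proposition F.1]{DST}.
\end{remark}

Throughout, $C$ denotes a positive constant which may change from line to line.

\section{Classical solutions}\label{classical}

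The first lemma combines Mather's a priori bound~\cite{M1} with Fathi's regularity theorem~\cite{F}. We recall the argument because we need uniform constants.

\begin{lemma}\label{apriori}
Each potential $V_*$ has a $C^2$ neighbourhood and a constant $R$ with the following property. If $u$ is a classical solution for a potential in that neighbourhood, then $|du|\le R$ and $du$ is $R$-Lipschitz. Consequently $\cG$ is closed.
\end{lemma}

\begin{proof}
Evaluating~\eqref{HJ} at a critical point of $u$ bounds $c$. By Fenchel's inequality, the increment of $u$ along a curve is at most its $(L-V+c)$-action, with equality along characteristics. By Peano's theorem a characteristic passes through every point. It is a $C^1$ minimizer, so it solves the Euler-Lagrange equation.

Comparison with a geodesic bounds its action on each unit time interval. By superlinearity its speed is bounded at some instant of that interval. Completeness for $V_*$ and continuous dependence on the equation then bound the speed at all instants. This bounds $d_xu$, and~\eqref{HJ} bounds $d_tu$.

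Take the segment of duration one of a characteristic ending at $q$. Deform it smoothly, keeping its initial point fixed, so that it ends at a variable point near $q$. The actions of these curves give a function which touches $u$ from above at $q$. Its $C^2$ norm is uniformly bounded on a ball of uniform radius. The segment starting at $q$ gives a similar function touching from below. Thus $u$ is uniformly semiconcave and semiconvex, and $du$ is uniformly Lipschitz. The last assertion follows from the Arzel\`a-Ascoli theorem.
\end{proof}

Let $u$ be a classical solution for $V$, with constant $c$ and field $X$. If $\theta=(p,E)$ is a covector at $q$ with $|p|\le R+1$, strict convexity of $H$ gives
\begin{equation}\label{convex}
(\theta-d_qu)(X)\le \HH(q,\theta)+V(q)-c-C^{-1}|p-d_xu|^2 .
\end{equation}

For the rest of this section {\it assume that $\cG$ has nonempty interior}. After subtracting a potential from $L$, there are an integer $k\ge2$ and a number $0<\beta<\frac12$ such that
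\begin{equation}\label{robust}
\|V\|_{C^k}\le2\beta\quad\Longrightarrow\quad V\in\cG .
\end{equation}
We take $\beta$ so small that lemma~\ref{apriori} applies to all these potentials with one constant $R$. Put
\[
\cB=\{V\in C^\infty(Q):\|V\|_{C^k}\le\beta\},\qquad \kappa=k(k+1)\dim Q .
\]
The constants below are uniform for $V\in\cB$.

\begin{lemma}\label{dense}
Let $u$ be a classical solution for some $V\in\cB$.
\begin{enumerate}
\item No characteristic of $u$ is periodic.
\item For $0<r\le1$, every segment of a characteristic of duration $Cr^{-\kappa}$ is $r$-dense in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ga:[0,T]\to Q$ be a characteristic with $T\ge1$ and $d(\ga(0),\ga(T))\le\de$, where $\de>0$ is small. Let $\Sigma$ be its image. Choose $z\in Q$ at maximal distance $2r$ from $\Sigma$. We claim that
\begin{equation}\label{hole}
r^{k+1}\le C\de^{1/k}.
\end{equation}

For $0<\rho\le\operatorname{diam}Q$, mollifying an indicator function gives a smooth $\psi_\rho:Q\to[0,1]$ which vanishes on $\Sigma$, equals one where $d(\cdot,\Sigma)\ge\rho$, and has $\|\psi_\rho\|_{C^k}\le C\rho^{-k}$. Hence there is a constant $\beta_0>0$ such that
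\[
W=\beta_0\,(\rho^k\psi_\rho+r^k\psi_r)
\]
satisfies $\|W\|_{C^k}\le\beta$ for every such $\rho$. We choose $\rho$ by
\[
\beta_0\rho^k=4R\de .
\]
If $r\le\rho$, then~\eqref{hole} holds. So assume $r>\rho$.

By~\eqref{robust} there is a classical solution $u'$ for $V-W$, with constant $c'$ and field $X'$. Put $w=u'-u$ and $\mu=c-c'$. At a critical point of $w$ the two equations give $\mu=W\ge0$. Applying~\eqref{convex} to each of the two solutions gives
\begin{equation}\label{two}
dw(X)\le W-\mu\le dw(X').
\end{equation}
Along $\ga$ we have $W=0$, so $w$ decreases at rate at least $\mu$. Its total decrease is at most $2R\de$. Therefore
\[
\mu\le2R\de,\qquad \osc_\Sigma w\le2R\de .
\]

Let $\Sigma_\rho$ be the closed $\rho$-neighbourhood of $\Sigma$. Outside $\Sigma_\rho$, the second inequality in~\eqref{two} gives
\[
dw(X')\ge2R\de+\beta_0r^k\psi_r .
\]
Since $w$ is bounded, the $X'$-orbit of $z$ meets $\Sigma_\rho$ both in the past and in the future. Consider the arc through $z$ between the nearest such times. It spends time at least $r/C$ in the ball of radius $r$ about $z$, where $\psi_r=1$. Thus $w$ increases by at least $r^{k+1}/C$ along this arc. On the other hand, the oscillation of $w$ on $\Sigma_\rho$ is at most $2R\de+4R\rho$. This proves~\eqref{hole}.

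For a periodic characteristic we may let $\de\to0$ in~\eqref{hole}. We get $\Sigma=Q$, which is impossible for a $C^1$ curve because $\dim Q\ge2$. This proves item~1.

Any segment of duration $C\de^{-\dim Q}$ contains two points at distinct integer times whose distance is at most $\de$. By~\eqref{hole} it is $C\de^{1/(k(k+1))}$-dense. This is item~2.
\end{proof}

\begin{lemma}\label{holder}
If $u$ and $u'$ are classical solutions for $V,V'\in\cB$, then
\[
\|du-du'\|_{C^0}\le C\,\|V-V'\|_{C^0}^{1/(2\kappa+2)} .
\]
In particular, the classical solution for $V\in\cB$ is unique up to an additive constant.
\end{lemma}

\begin{proof}
Let $\|V-V'\|_{C^0}\le\de\le1$ with $\de>0$, and put $w=u'-u$. Evaluating the equations at a critical point of $w$ gives $|c-c'|\le\de$. By~\eqref{convex}, $dw(X)\le2\de$.

Follow the characteristic of $u$ from a minimum point of $w$ until it is within distance $r$ of a maximum point. By lemma~\ref{dense},
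\[
\osc w\le C\de\, r^{-\kappa}+Cr .
\]
Take $r=\de^{1/(\kappa+1)}$. Since $dw$ is uniformly Lipschitz, we have $\|dw\|_{C^0}\le C(\osc w)^{1/2}$, and the estimate follows.
\end{proof}

\section{Oscillating potentials}\label{oscillating}

This section does not use assumption~\eqref{robust}. Fix a Lipschitz section $q\mapsto P(q)\in T^*_xM$ with $|P|\le R$. Let $\omega_e$, $e\in\R^b$, be smooth closed one-forms on $M$ which depend linearly on $e$. We also regard them as forms on $Q$.

Fix integers $s\ge3$ and $J\ge2$. The small parameter $\la$ ranges over the reciprocals of large integers, and
\[
\e=\la^s,\qquad \eta=\la\e^2 .
\]
Constants may depend on $s$ and $J$, but never on $\la$ or $e$.

\begin{proposition}\label{imitate}
For small $\la$ there are a smooth function $\KK(q,\theta)$, defined for $|p|\le R+3$, and a continuous family of potentials $U_e$, $|e|\le\eta$, with the following properties.
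\begin{enumerate}
\item $\|U_e\|_{C^j}\le C_j\,\e\la^{-2j}$ for every $j$.
\item For each $e$ there is a smooth function $S_e(q,p)$, defined for $|p|\le R+2$, with $\|S_e\|_{C^j}\le C_j\,\e\la^{2-2j}$ for every $j$. The time one map $\Psi_e$ of its Hamiltonian flow on $T^*Q$ satisfies, for $|p|\le R+1$,
\[
\bigl|(\HH+U_e)\circ\Psi_e(q,\theta)-\KK(q,\theta+\omega_e)\bigr|
\le C\bigl(\la+|p-P(q)|\bigr)^J .
\]
\end{enumerate}
\end{proposition}

The function $\KK$ does not depend on $e$. The potential $U_0$ will not be zero. It is a background of waves, and $U_e$ is obtained by modulating their amplitudes.

\subsection*{The waves}
Embed $M$ in some $\R^d$. For each $\zeta\in\{0,1,\dots,J+2\}^d$ take $J+1$ copies of the function $x\mapsto\zeta\cdot x$ on $M$. List all these functions as $f_1,\dots,f_I$. Choose $\sigma_1<\dots<\sigma_I$ in $2\pi\Z$ and put
\[
\Omega_i(q,p)=\sigma_i+df_i(H_p),\qquad
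G_i(q,p)=\frac{H_{pp}(df_i,df_i)}{4\,\Omega_i^2}.
\]
If $\sigma_1$ is large and the sequence grows fast enough, then
\begin{equation}\label{nonres}
|\nu\cdot\Omega|\ge1\qquad\text{for } |p|\le R+3,\quad \nu\in\Z^I,\quad 0<|\nu|_1\le J .
\end{equation}
We fix such a choice. It does not depend on $\la$.

\begin{lemma}\label{span}
For every $q$ and every $|p_0|\le R+2$, the $J$-jets at $p_0$ of the functions $p\mapsto G_i(q,p)$ span the space of all $J$-jets of functions of $p$.
\end{lemma}

\begin{proof}
Use $y=H_p(q,p)-H_p(q,p_0)\in T_xM$ as a coordinate near $p_0$. Fix a grid point $\zeta$ and let $\x=\xi_\zeta$ denote the differential at $x$ of the corresponding function. The $J+1$ associated functions $4G_i$ have the form
\[
H_{pp}(\xi_\zeta,\xi_\zeta)\,\bigl(\Omega+\xi_\zeta(y)\bigr)^{-2},
\]
with $J+1$ distinct nonzero constants $\Omega$. Now
\[
(\Omega+z)^{-2}=\sum_{j\ge0}(j+1)(-z)^j\,\Omega^{-j-2}.
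\]
By Vandermonde's determinant, the span contains the $J$-jets of
\begin{equation}\label{jets}
H_{pp}(\xi_\zeta,\xi_\zeta)\;\xi_\zeta(y)^j,\qquad 0\le j\le J .
\end{equation}
These jets are polynomials in $\zeta$ of degree at most $J+2$. By interpolation on the grid, the span contains them for all $\zeta\in\R^d$, hence for every covector $\xi\in T_x^*M$.

If $\xi\ne0$, then~\eqref{jets} is a positive multiple of $\xi(y)^j$ plus terms of higher order. The $j$-th powers of linear forms span the homogeneous polynomials of degree $j$. The lemma follows by descending induction on $j$.
\end{proof}

Let $\cS$ be the class of families, indexed by $\la$ and possibly by $e$, of smooth functions $g(q,p)$ on $\{|p|\le R+2\}$ which satisfy
\[
|\partial_q^{\,j}\partial_p^{\,l}g|\le C_{jl}\,\la^{-|j|}
\]
in a fixed finite atlas, for all multi-indices $j,l$. It is an algebra, stable under $\la\partial_q$ and $\partial_p$.

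Mollifying $P$ at scale $\la$ gives a section $\bar P$ with components in $\cS$ and $|\bar P-P|\le C\la$. By lemma~\ref{span}, the smooth bundle map which sends $A\in\R^I$ to the $J$-jet of $\sum A_iG_i$ is onto. It therefore has a smooth linear right inverse. Apply this inverse to the $J$-jet of $g(q,\cdot)$ at $\bar P(q)$. We obtain linear operators $\Lambda_i:\cS\to\cS$, whose values do not depend on $p$, such that
\begin{equation}\label{inverse}
\Bigl|g-\sum_i(\Lambda_ig)\,G_i\Bigr|\le C\,|p-\bar P(q)|^{J+1}
\qquad\text{for } g\in\cS .
\end{equation}

\subsection*{Averaging}
Define the phases
\[
\vr_i(q)=\la^{-2}\bigl(\sigma_it+f_i(x)\bigr).
\]
They are well defined modulo $2\pi$ on $Q$. An {\it amplitude} is a tuple $a=(a_1,\dots,a_I)$ of real elements of $\cS$ which do not depend on $p$. Its {\it scaled derivatives} are the functions $(\la\partial_q)^ja_i$, including the $a_i$ themselves. Here derivatives are taken along a fixed finite spanning family of vector fields on $Q$.

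\begin{lemma}\label{average}
There is a polynomial $\cR(a)$ in the scaled derivatives, with coefficients in $\cS$, with the following property. Given an amplitude $a$, let
\[
U=\e\sum_ia_i\cos\vr_i .
\]
Then there is a function $S(q,p)$ with $\|S\|_{C^j}\le C_j\,\e\la^{2-2j}$, whose time one map $\Psi$ satisfies, for $|p|\le R+1$,
\[
(\HH+U)\circ\Psi=\HH+\e^2\Bigl(\sum_ia_i^2G_i+\la\cR(a)\Bigr)+O(\la^J).
\]
\end{lemma}

\begin{proof}
For $m\ge1$ let $\cP_m$ be the space of finite formal sums
\[
F=\sum_{|\nu|_1\le m}g_\nu\,\exp(\mathrm i\,\nu\cdot\vr),
\]
where each $g_\nu$ is a homogeneous polynomial of degree $m$ in the scaled derivatives, with complex coefficients in $\cS$. Write $\langle F\rangle=g_0$. When an amplitude is substituted, $F$ becomes a function of $(q,p)$ with $C^j$ norm $O(\la^{-2j})$.

Let $\{F,G\}$ be the derivative of $F$ along the Hamiltonian flow of $G$, and put
\[
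[F,G]=\la^2\{F,G\}.
\]
Each term of a Poisson bracket contains exactly one derivative in $q$. Hence
\[
[\cP_m,\cP_{m'}]\subset\cP_{m+m'}.
\]
Moreover
\[
\bigl[\HH,\,g\exp(\mathrm i\,\nu\cdot\vr)\bigr]
=\bigl(-\mathrm i\,(\nu\cdot\Omega)\,g+\la Dg\bigr)\exp(\mathrm i\,\nu\cdot\vr),
\]
where $Dg=\la\{\HH,g\}$ is a polynomial of the same kind as $g$.

For $0<|\nu|_1\le J$, the function $1/(\nu\cdot\Omega)$ belongs to $\cS$ by~\eqref{nonres}. So the operator $-\mathrm i\,\nu\cdot\Omega+\la D$ is inverted modulo $\la^J$ by a truncated Neumann series. Thus for every $F\in\cP_m$, $m\le J$, there is $\chi\in\cP_m$ with
\begin{equation}\label{homological}
[\HH,\chi]+F-\langle F\rangle\in\la^J\cP_m .
\end{equation}
The function $\chi$ is real if $F$ is real.

We look for $S$ in the form
\[
S=\la^2\sum_{m=1}^J\e^m\chi_m,\qquad \chi_m\in\cP_m .
\]
Such a function has the required bounds. Its flow moves points by $O(\e)$ in time one, so $\Psi$ is defined for $|p|\le R+1$. Each bracket with $S$ contributes a factor $\e$. Taylor's formula along the flow therefore gives
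\[
(\HH+U)\circ\Psi=\HH+\sum_{m=1}^J\e^m\bigl([\HH,\chi_m]+F_m\bigr)+O(\e^{J+1}),
\]
where $F_m\in\cP_m$ is determined by $\chi_1,\dots,\chi_{m-1}$. Choose the $\chi_m$ successively by~\eqref{homological}, with $F=F_m$. Then
\[
(\HH+U)\circ\Psi=\HH+\sum_{m=1}^J\e^m\langle F_m\rangle+O(\la^J).
\]

It remains to compute the first two means. We have $F_1=\sum a_i\cos\vr_i$, so $\langle F_1\rangle=0$ and
\[
\chi_1\equiv\sum_i\frac{a_i\sin\vr_i}{\Omega_i}\pmod{\la\cP_1}.
\]
Next, modulo $\la\cP_2$,
\begin{align*}
F_2&=[F_1,\chi_1]+\tfrac12\bigl[[\HH,\chi_1],\chi_1\bigr]
\equiv\tfrac12\,\la^2\,\partial_xF_1\cdot\partial_p\chi_1\\
&\equiv\frac12\sum_{i,j}a_ia_j\sin\vr_i\,\sin\vr_j\;
\frac{H_{pp}(df_i,df_j)}{\Omega_j^2}.
\end{align*}
The mean of the last expression is $\sum a_i^2G_i$. The rest of $\langle F_2\rangle$, and the terms $\e^{m-2}\langle F_m\rangle$ with $m\ge3$, all contain a factor $\la$. Their sum defines $\la\cR(a)$.
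\end{proof}

\noindent{\bf Proof of proposition~\ref{imitate}:}

Put
\[
\KK=\HH+\e^2\sum_iG_i,\qquad
g_e(q,p)=\e^{-2}\bigl(\KK(q,\theta+\omega_e)-\KK(q,\theta)\bigr).
\]
The function $g_e$ does not depend on $E$. Since $|e|\le\la\e^2$, it belongs to $\la\cS$.

Define tuples $A^0,\dots,A^{J+1}$ of functions on $Q$ by $A_i^0=1$ and
\[
A_i^{j+1}=1+\Lambda_i\Bigl(g_e-\la\,\cR\bigl(\sqrt{A^j}\,\bigr)\Bigr),
\]
the square root being taken in each component. By induction $A_i^j\in1+\la\cS$. So for small $\la$ the square roots are defined and are amplitudes.

If two of these tuples differ by elements of $\la^j\cS$, the same is true of their square roots. Since $\cR$ is a polynomial, it is also true of the corresponding values of $\cR$. A second induction now gives
\[
A_i^{j+1}-A_i^j\in\la^{j+1}\cS .
\]

Take $a=\sqrt{A^J}$, and let $U_e$ and $S_e$ be given by lemma~\ref{average}. The potential $U_e$ depends continuously on $e$ and satisfies item~1. By~\eqref{inverse},
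\begin{align*}
\sum_ia_i^2G_i&=\sum_iA_i^{J+1}G_i+O(\la^{J+1})\\
&=\sum_iG_i+g_e-\la\cR(a)+O\bigl(\la^{J+1}+|p-\bar P|^{J+1}\bigr).
\end{align*}
Substituting in lemma~\ref{average} and using $|\bar P-P|\le C\la$, we get
\[
(\HH+U_e)\circ\Psi_e=\KK+\e^2g_e+O\bigl((\la+|p-P|)^J\bigr).
\]
This is item~2.
\qed

\section{Closing a characteristic}\label{closing}

\noindent{\bf Proof of theorem~\ref{main}:}

By lemma~\ref{apriori}, $\cG$ is closed. Suppose that it has nonempty interior, and use the notation of section~\ref{classical}. We shall find a potential in $\cB$ with a periodic characteristic, contrary to lemma~\ref{dense}.

Let $\Pi:M\to\T^b$ be the fibration and let $N$ be its fibre. For $e\in\R^b$ put $\omega_e=\Pi^*(e\cdot dz)$. Let $\bar u$ be the classical solution for $V=0$. Apply proposition~\ref{imitate} with
\[
P=d_x\bar u,\qquad s=2\kappa+2,\qquad J=(2s+1)(\kappa+3)+1 .
\]
With this choice,
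\begin{equation}\label{order}
\la^J=\la\,\eta^{\kappa+3}.
\end{equation}

Since $s>2k$, all the potentials $U_e$ belong to $\cB$ when $\la$ is small. Let $u_e$, $c_e$ and $X_e$ be their classical solutions, constants and characteristic fields. By lemma~\ref{holder}, $X_e$ depends continuously on $e$, and
\begin{equation}\label{tube}
|d_xu_e-P|\le C\e^{1/(2\kappa+2)}=C\la .
\end{equation}

\medskip
{\it Step 1: transport of the solutions.}
Let $\tau_e(q,\theta)=(q,\theta+\omega_e)$ and
\[
\Theta_e=\Psi_0\circ\tau_e\circ\Psi_e^{-1}.
\]
This map and its inverse move points by $O(\e)$. They are $O(\e\la^{-2})$-close to the identity in the $C^1$ topology. Applying item~2 of proposition~\ref{imitate} to $e$ and to $0$, we find that
\begin{equation}\label{conj}
(\HH+U_0)\circ\Theta_e=\HH+U_e+O(\la^J)
\end{equation}
wherever $|p-P|=O(\la)$.

A Hamiltonian isotopy which is sufficiently $C^1$-close to the identity takes the graph of a closed Lipschitz one-form to another such graph, in the same cohomology class. For smooth forms this follows from the inverse function theorem and from exactness of the isotopy. The closeness needed depends only on the bounds for the form and for its Lipschitz constant, so the Lipschitz case follows by smoothing.

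Consequently $\Theta_e$ takes the graph of $du_e$ to the graph of a form $\omega_e+dv$. Likewise $\Theta_e^{-1}$ takes the graph of $du_0$ to the graph of a form $-\omega_e+dv'$. The differentials of $v$ and $v'$ are uniformly bounded and uniformly Lipschitz. By~\eqref{tube} and~\eqref{conj},
\begin{align*}
\HH(q,\omega_e+dv)+U_0&=c_e+O(\la^J),\\
\HH(q,-\omega_e+dv')+U_e&=c_0+O(\la^J).
\end{align*}
Insert these in~\eqref{convex}, first for $u_0$ and then for $u_e$. With
\[
h=|\omega_e+d_x(v-u_0)|,
\]
we obtain
\begin{align}
\bigl(\omega_e+d(v-u_0)\bigr)(X_0)&\le c_e-c_0+C\la^J-C^{-1}h^2,\label{first}\\
\bigl(-\omega_e+d(v'-u_e)\bigr)(X_e)&\le c_0-c_e+C\la^J.\label{second}
\end{align}

\medskip
{\it Step 2: the drift.}
Let $|e|=\eta$. Since $N$ is connected, there are fixed loops in $M$ whose images under $\Pi$ form the standard basis of $H_1(\T^b,\Z)$. At each time, the periods of $\omega_e+d_x(v-u_0)$ on these loops are the components of $e$. Hence $\max h\ge\eta/C$. As $h$ is uniformly Lipschitz, we have $h\ge\eta/C$ on a ball in $Q$ of radius $\eta/C$.

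By lemma~\ref{dense}, a segment of an $X_0$-orbit of duration $C\eta^{-\kappa}$ spends time at least $\eta/C$ in that ball. So for large $T$, every segment $\ga_0$ of duration $T$ satisfies
\[
\int_0^Th(\ga_0(t))^2\,dt\ge C^{-1}\eta^{\kappa+3}\,T .
\]
Integrate~\eqref{first} along $\ga_0$. Integrate~\eqref{second} along any segment $\ga_e$ of an $X_e$-orbit of the same duration, and add the two results. The constants $c_0$ and $c_e$ cancel, and we get
\[
\int_{\ga_e}\omega_e-\int_{\ga_0}\omega_e
\ge\bigl(C^{-1}\eta^{\kappa+3}-C\la^J\bigr)\,T-C .
\]
By~\eqref{order}, the coefficient of $T$ is positive for small $\la$. Fix such a $\la$. Then there is $\de>0$ such that for large $T$, for all $|e|=\eta$ and for all such segments,
\begin{equation}\label{drift}
\int_{\ga_e}\omega_e-\int_{\ga_0}\omega_e\ge\de\,T .
\end{equation}

\medskip
{\it Step 3: the fixed point.}
Let $\widetilde M$ be the pull-back of the bundle $M$ to $\R^b$. It is a trivial bundle, and we identify it with $\R^b\times N$. For $n\in\Z^b$ let $\Delta_n$ be the deck transformation which covers $z\mapsto z-n$. Let $\ell(n)$ be the alternating sum of the traces of $\Delta_n$ on $H_*(\widetilde M,\R)=H_*(N,\R)$. Then $\ell(0)$ is the Euler characteristic of $N$, so it is not zero.

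By the Cayley-Hamilton theorem, $\ell$ satisfies in each variable a linear recurrence of order $\dim H_*(N,\R)$, which can be solved in both directions. So $\ell$ cannot vanish on a whole lattice cube with that many points on each side. Hence there is $D>0$ such that every point of $\R^b$ is within distance $D$ of some $n$ with $\ell(n)\ne0$.

Take a large integer $T$ with $\de T>D\eta$. The time $T$ map of $X_e$ preserves $M\times\{0\}$. Lifting the flow gives maps $F_e:\widetilde M\to\widetilde M$, homotopic to the identity and continuous in $e$. Fix $y_0\in N$. Choose $n$ with $\ell(n)\ne0$ within distance $D$ of the $\R^b$-component of $F_0(0,y_0)$, and write
\[
\Delta_n F_e(0,y)=\bigl(Z(e,y),Y(e,y)\bigr)\in\R^b\times N .
\]
The integral of $\omega_e$ along a curve is the scalar product of $e$ with the displacement in $\R^b$ of its lift. Therefore~\eqref{drift} gives
\begin{equation}\label{outward}
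e\cdot Z(e,y)\ge\de T-D\eta>0\qquad\text{for } |e|=\eta,\ y\in N .
\end{equation}

Let $B=\{|e|\le\eta\}$, and let $\operatorname{pr}:\R^b\to B$ be the nearest point projection. The continuous map
\[
(e,y)\longmapsto\bigl(\operatorname{pr}(e-Z(e,y)),\,Y(e,y)\bigr)
\]
of $B\times N$ has Lefschetz number $\ell(n)\ne0$. So it has a fixed point $(e,y)$. (When $M$ is a torus this is Brouwer's theorem.) If $Z(e,y)$ were not zero, we would have $|e|=\eta$ and $Z(e,y)$ would be a negative multiple of $e$, contrary to~\eqref{outward}.

Thus $\Delta_nF_e(0,y)=(0,y)$, and $X_e$ has a periodic orbit. Since $U_e\in\cB$, this contradicts item~1 of lemma~\ref{dense}.
\qed

\bigskip

\noindent{\bf Proof of theorem~\ref{nowhere}:}

We use the following standard facts~\cite{M1,M3,CIS}.
\begin{itemize}
\item The Aubry set is compact and nonempty. It is a union of orbits of a Lipschitz vector field on $Q$.
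\item Along these orbits, the increment of a weak KAM solution equals the critical action. Along any other curve it is at most the critical action.
\item On the Aubry set, a weak KAM solution is differentiable and satisfies~\eqref{HJ}, and its differential is Lipschitz.
\end{itemize}

Fix a closed ball $K\subset Q$ of positive radius, and let
\[
\mathcal Z_K=\{V:K\subset\cN(V)\}.
\]
The critical value is continuous in $V$. The speeds of minimizers are bounded locally uniformly in $V$, as in lemma~\ref{apriori}. Hence semistatic curves for $V_j\to V$ subconverge to semistatic curves for $V$, and $\mathcal Z_K$ is closed. Since countably many balls suffice, it is enough to show that $\mathcal Z_K$ has empty interior.

Suppose not. By theorem~\ref{main}, the interior contains some $V\notin\cG$. Let $\Sigma$ be a minimal invariant subset of the Aubry set of $L-V$. Then $\Sigma\ne Q$, for otherwise a weak KAM solution would be classical. The boundary of $\Sigma$ is therefore nonempty, closed and invariant. By minimality it equals $\Sigma$, so $\Sigma$ is nowhere dense.

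Choose a smooth $W\ge0$ whose zero set is $\Sigma$, so small that $V-W\in\mathcal Z_K$. Since $\Sigma$ carries a minimizing measure, $L-V$ and $L-V+W$ have the same critical value $c$. Let $u$ be a weak KAM solution for $L-V$. Let $\ga$ be a semistatic curve for $L-V+W$, regarded as a curve in $Q$, and let $I_j$ be its $(L-V+W+c)$-action on $[-j,j]$. Then
\begin{equation}\label{lower}
I_j\ge u(\ga(j))-u(\ga(-j))+\int_{-j}^jW(\ga(t))\,dt .
\end{equation}

Comparison with curves of duration one bounds $I_j$ from above. So $W\circ\ga$ is integrable. It is also Lipschitz, and hence $\ga(t)$ tends to $\Sigma$ as $t\to\pm\infty$.

By minimality, there are orbit segments in $\Sigma$, starting and ending at integer times, whose endpoints are at distance $o(1)$ from $\ga(-j)$ and $\ga(j)$. Adjusting their ends over unit time intervals and using that $\ga$ is semistatic, we get
\[
I_j\le u(\ga(j))-u(\ga(-j))+o(1).
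\]
Together with~\eqref{lower}, this gives $W\circ\ga\equiv0$. Thus $K\subset\cN(V-W)\subset\Sigma$, which is impossible because $\Sigma$ is nowhere dense.
\qed

\end{document}
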